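\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exam}[thm]{Example}

\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Zmu}{\mathbb{Z}_p\llbracket\mu\rrbracket}
\newcommand{\pst}{\llbracket t\rrbracket}
\newcommand{\pq}{[p]_q}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\len}{\mathrm{length}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Ainf}{A_{\inf}}
\newcommand{\BdR}{B_{\mathrm{dR}}}
\newcommand{\OBdR}{\mathcal{O}B_{\textup{log-dR}}}
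\newcommand{\OBcr}{\mathcal{O}B_{\textup{log-cris}}}
\newcommand{\OD}{\mathcal{O}D_{\textup{log-cris}}}
\newcommand{\iso}{\xrightarrow{\ \sim\ }}

\title{Weakly admissible isocrystals and log-crystalline local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective scheme over the Witt vectors of a finite field, equipped with a relative simple normal crossing divisor. We determine which filtered log $F$-isocrystals on $X$ come from log-crystalline $\Zp$-local systems, with no restriction on the rank, the weights, the dimension or the prime. The degree of the Griffiths line bundle is bounded above by a Newton degree, which does not involve the filtration, and an isocrystal is admissible exactly when it is weakly admissible and this bound is attained. The proof rests on an extension of Fontaine--Laffaille--Faltings theory to all weights, which also gives a finite linear-algebraic criterion for admissibility over a small affine base.
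\end{abstract}

\maketitle

\section{Introduction}

\subsection{Admissible and weakly admissible modules}

A crystalline representation is determined by its filtered $\varphi$-module, and the modules obtained in this way are called \emph{admissible}. Over a local field, Colmez and Fontaine \cite{CF} recognised them by a numerical condition, \emph{weak admissibility}. Crystalline local systems over a smooth base were introduced by Faltings \cite{Fal} and Brinon \cite{Bri}. Recently, Abhinandan and Benois \cite{AB} studied their analogue in the presence of a horizontal divisor, and classified lattices in log-crystalline representations by Wach modules. In all these settings local systems embed into filtered $F$-isocrystals, but the image has not been described. Andreatta--Iovita \cite[before Proposition 3.13]{AI} single this out as a difficult question, and Pentland \cite{Pen} asks for a characterisation by linear algebra.

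\subsubsection{The objective of this paper}

We answer this question over an absolutely unramified base, in all weights. Over a small affine algebra the answer is the existence of a lattice, in a module of finite rank, satisfying one equation (Theorem \ref{intro:local}). Over a projective base it is numerical (Theorem \ref{intro:main}). The latter is a relative form of the Colmez--Fontaine theorem and is our main result.

\subsubsection{Local fields}

Let $\kappa$ be a perfect field of characteristic $p$, $O_F=W(\kappa)$ and $F=O_F[1/p]$. A filtered $\varphi$-module $D$ over $F$ has a Hodge number $t_H(D)=\sum_i i\dim\gr^iD$ and a Newton number $t_N(D)=v_p(\det\varphi)$. It is weakly admissible if $t_H(D')\leqslant t_N(D')$ for all subobjects, with equality for $D'=D$.

\begin{thm}[{\cite[Th\'eor\`eme A]{CF}}]\label{thm:CF}
A filtered $\varphi$-module over $F$ is admissible if and only if it is weakly admissible.
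\end{thm}

\subsubsection{The relative case}

Brinon \cite{Bri} settled the case of rank one and proposed a pointwise notion of weak admissibility; Moon \cite{Moo} showed that it is not equivalent to admissibility. When the weights lie in an interval of length at most $p-2$, Faltings \cite{Fal} constructs local systems from strongly divisible lattices in $D$, extending \cite{FL}. Relative Breuil modules allow ramification, but the weights must again be small \cite{DW}.

\subsection{Main results}

After a Tate twist, we may suppose that all filtrations have their jumps in $[-h,0]$. We fix an integer $m\geqslant 2$ with $m>h$.

\subsubsection{Strongly divisible lattices}

Let $R$ be a small affine $O_F$-algebra with horizontal log-structure as in \cite{AB}, with logarithmic fundamental group $G_R$. Put $A=R\llbracket\mu\rrbracket$ and $q=1+\mu$. For a filtered $(\varphi,\partial)$-module $D$ over $R[1/p]$, the connection defines an action of the relative cyclotomic group $\Gamma$ on $D^{(m)}=D\otimes_RA/\mu^m$. A \emph{$q$-lattice} is a $\Gamma$-stable $A$-lattice $\Lambda\subset D^{(m)}$ which is flat over $\Zp[\mu]/\mu^m$. The pullback $\varphi^*\Lambda$ lives on $(q^p-1)^m=0$. We impose the Hodge filtration on it at $q=\zeta_p$, restrict to $q=1$ and apply the Frobenius of $D$. The result is a new $q$-lattice $\cL\Lambda$, and $\Lambda$ is called \emph{strongly divisible} if $\cL\Lambda=\Lambda$.

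\begin{thm}[Theorem \ref{thm:local}]\label{intro:local}
The module $D$ is admissible if and only if $D^{(m)}$ contains a strongly divisible lattice. Such lattices correspond bijectively to the $G_R$-stable $\Zp$-lattices in the associated log-crystalline representation.
\end{thm}

\subsubsection{Hodge and Newton degrees}

Now let $\kappa$ be finite, $X$ a connected smooth projective $O_F$-scheme with a polarisation, and $Z\subset X$ a relative simple normal crossing divisor, possibly empty. Fix a finite atlas of small affine charts. Let $D$ be a filtered log $F$-isocrystal on $(X,Z)$. We call $D$ \emph{weakly admissible} if $t_H(D')\leqslant t_N(D')$ for every sub-$F$-isocrystal $D'$ defined on the whole of $X$, with equality for $D'=D$.

The numbers $t_H$ and $t_N$ count ranks and lengths. Counting degrees instead gives two further invariants. The first is the \emph{Hodge degree}
\[
d_H(D)=\textstyle\sum_i i\deg\gr^iD .
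\]
For the second, let $\Lambda$ be a $q$-lattice on $X$ (Definition \ref{defi:global}). Its reduction modulo $\mu$ is a lattice $M\subset D$, and $d_N(\Lambda)$ is $1/p$ times the degree of the virtual torsion sheaf $M/\varphi^*M$ (see Definition \ref{defi:newton} for the precise formula). The \emph{Newton degree} $d_N(D)$ is the infimum of the numbers $d_N(\Lambda)$. For given $m$ it does not depend on the filtration.

\subsubsection{The admissibility theorem}

\begin{thm}[Theorem \ref{thm:main}]\label{intro:main}
One always has $d_H(D)\leqslant d_N(D)$. The isocrystal $D$ comes from a log-crystalline $\Zp$-local system if and only if it is weakly admissible and $d_H(D)=d_N(D)$.
\end{thm}

No hypothesis is made on the fibres of $D$: their weak admissibility is a consequence. If the $F$-isocrystal is irreducible, admissibility amounts to the two equalities $t_H=t_N$ and $d_H=d_N$. The second equality cannot be dropped, even if all fibres are weakly admissible and the graded Higgs bundle is stable (Example \ref{exam:counter}).

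The proof studies the orbits of $\cL$. The defect $d_N(\Lambda)-d_H(D)$ is multiplied by $p$ at each step and is bounded below, so it is non-negative. If it vanishes, then an unbounded orbit would converge to a destabilising subobject defined on all of $X$. Hence for weakly admissible $D$ the orbit is bounded, and at the generic point of the special fibre it becomes periodic. An extension theorem turns a periodic point into Wach modules on all the charts.

\subsection{Relation to previous works}

Crystalline local systems are classified by analytic prismatic $F$-crystals in \cite{DLMS,GR}, and by Wach modules in \cite{Abh,AB}. These theorems do not decide whether a given isocrystal occurs. We use the results of \cite{AB} recalled in Theorem \ref{thm:AB}, as well as Theorem \ref{thm:CF}.

For $m=h=1$, the formula defining $\cL$ gives Laffaille's operator \cite{Laf}. Modification along the zeros of $\pq=(q^p-1)/(q-1)$ is the mechanism of \cite{Ber,Kis}, and Genestier--Lafforgue \cite{GL} iterate such modifications over a point in all weights. Lifting from $\mu^{p-1}=0$ is used in the Fontaine--Laffaille range by Wach \cite{Wac} and Tsuji \cite{Tsu}. In Theorem \ref{intro:local} the lattice in $D^{(m)}$ is no longer required to come from a lattice in $D$, and this removes the bound on the weights.

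The global argument is modelled on the Higgs--de Rham flow of Lan--Sheng--Zuo \cite{LSZ} and Langer \cite{Lan,Lan2}, where Chern numbers are scaled by powers of $p$ and periodicity comes from boundedness over a finite field. That flow needs small weights and produces a Frobenius structure, whereas here the Frobenius is given. Lemma \ref{lem:algebraic} adapts Langton's limit argument, and Lemma \ref{lem:ML} is a Mittag-Leffler argument of the kind found in \cite{SGA2}. We do not treat ramified base fields, and Theorem \ref{intro:main} uses the finiteness of $\kappa$.

\medskip
\noindent\textbf{Outline of the paper.} Section \ref{sec:prelim} recalls Wach modules and recovers the filtered module from them. Section \ref{sec:local} proves Theorem \ref{intro:local} and the extension theorem. Section \ref{sec:degrees} defines the Newton degree and computes its behaviour under $\cL$. Section \ref{sec:main} proves Theorem \ref{intro:main} and gives examples. Two lemmas of commutative algebra are placed in the appendix.

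\section{Preliminaries}\label{sec:prelim}

\subsection{Base rings and filtered modules}

In this section and the next, $\kappa$ is any perfect field of characteristic $p$. Let $R$ be a \emph{small} algebra, that is, a $p$-adically completed \'etale algebra over $O_F\langle x_1^{\pm1},\dots,x_a^{\pm1},x_{a+1},\dots,x_d\rangle$ with connected special fibre. It carries the log-structure of $x_{a+1}\cdots x_d=0$ and the Frobenius with $\varphi(x_i)=x_i^p$. Let $k$ be the fraction field of $R/p$, let $O_L$ be the completion of $R_{(p)}$, and put $O_{L'}=W(k^{\mathrm{perf}})$. The maps $R\to O_L\to O_{L'}$, with $x_i\mapsto[x_i]$, are flat and commute with $\varphi$.

Set $A=R\llbracket\mu\rrbracket$, $A_L=O_L\llbracket\mu\rrbracket$, $q=1+\mu$ and $t=\log q$. The Frobenius of $A$, with $\varphi(q)=q^p$, is finite free. The group $\Gamma=\Zp(1)^d\rtimes\Gamma_F$ acts on $A$: the generators $\gamma_i$ of $\Zp(1)^d$ fix $q$ and send $x_j$ to $q^{\delta_{ij}}x_j$, while $\Gamma_F$ fixes $R$ and acts on $q$ through the cyclotomic character $\chi$. The algebraic definitions below apply equally with $O_L$ or $O_{L'}$ in place of $R$.

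\begin{defi}
A \emph{$(\varphi,\partial)$-module} is a finite projective $R[1/p]$-module $D$ with an integrable logarithmic connection and a horizontal isomorphism $\varphi^*D\iso D$. We write $\partial_i$ for the action of $x_i\,\partial/\partial x_i$. The module is \emph{filtered} if it has a finite decreasing filtration with projective graded pieces satisfying Griffiths transversality.
\end{defi}

Put $D^{(j)}=D\otimes_RA/\mu^j$ and $D\pst=\lim_jD^{(j)}$. We let $\Gamma_F$ act trivially on $D$ and $\gamma_i$ act by $\exp(t\partial_i)$. This defines a semilinear action of $\Gamma$ on $D^{(j)}$. The linearised Frobenius $\Phi\colon\varphi^*D^{(j)}\to D^{(j)}$ is $\Gamma$-equivariant and identifies $D^{(j)}$ with $(\varphi^*D^{(j)})/\mu^j$.

\subsection{Wach modules}

A \emph{Wach module} is a finitely generated $A$-module $N$, flat over $\Zmu$, with a semilinear action of $\Gamma$ which is trivial on $N/\mu$, and an equivariant isomorphism $\varphi_N\colon(\varphi^*N)[1/\pq]\iso N[1/\pq]$. By Lemma \ref{lem:flat} this agrees with \cite[Definition 4.1]{AB}. Let $\iota\colon A\to\Ainf(\overline R)$ be the embedding with $\iota(x_i)=[x_i^\flat]$ and $\iota(q)=[\varepsilon]$.

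\begin{thm}[{\cite[Theorem 6.12, Propositions 4.5 and 4.9, Section 5.3.2]{AB}}]\label{thm:AB}
There is an equivalence $T\mapsto N(T)$ from $G_R$-stable lattices in log-crystalline representations to Wach modules. Put $V=T[1/p]$ and $N=N(T)$.
\begin{enumerate}
\item[\textup{(1)}] The module $N[1/p]$ is projective over $A[1/p]$, and there is a $(\varphi,G_R)$-equivariant isomorphism $\Ainf(\overline R)[1/\mu]\otimes_AN\iso\Ainf(\overline R)[1/\mu]\otimes_{\Zp}T$.
\item[\textup{(2)}] The module $D=\OD(V)$ is a filtered $(\varphi,\partial)$-module, equal to $(\OBdR\otimes V)^{G_R}$, and the comparison map $\OBdR\otimes_RD\to\OBdR\otimes V$ is an isomorphism of filtered modules.
\end{enumerate}
\end{thm}

Without boundary the equivalence is proved in \cite{Abh}, and for $d=0$ in \cite{Ber}. A filtered module is \emph{admissible} if it has the form $\OD(V)$. In that case $V=(\Fil^0(\OBcr\otimes_RD))^{\varphi=1,\partial=0}$, and this description does not depend on the coordinates.

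\subsection{The filtered module of a Wach module}

\begin{lem}\label{lem:DN}
Let $N$ be a Wach module over $A$ or $A_L$, and $\widehat N=\lim_jN[1/p]/\mu^j$. Then $D_N=\widehat N^{\Gamma_F}$ is a $(\varphi,\partial)$-module, and $\widehat N=D_N\pst$ compatibly with $\varphi$ and $\Gamma$.
\end{lem}
\begin{proof}
The abelian group $\Gamma_F$ acts $R$-linearly on $\widehat N$, and through $\chi^j$ on the $j$-th graded piece. These characters are distinct, so $D_N\iso N[1/p]/\mu$ and $\widehat N=D_N\pst$. The operators $\partial_i=t^{-1}\log\gamma_i$ commute with $\Gamma_F$ and with each other, so they define an integrable connection on $D_N$. The Frobenius acts on $\widehat N$ because $\pq$ is invertible there, and it commutes with $\Gamma$. Hence it preserves $D_N$ and is horizontal.
\end{proof}

Let $\widehat A$ be the $\pq$-adic completion of $A[1/p]$. The map $\varphi\colon A\to\widehat A$ extends to $R[1/p]\pst$, so $\widehat A\otimes_A\varphi^*N=\widehat A\otimes_{\varphi,R}D_N$.

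\begin{prop}\label{prop:comparison}
In the situation of Theorem \ref{thm:AB}, there is a natural isomorphism of $(\varphi,\partial)$-modules $D_N\iso D$. Under it,
\begin{equation}\label{eq:hodge}
\widehat A\otimes_A\varphi_N^{-1}(N)=\textstyle\sum_i\pq^{-i}\,\widehat A\otimes_{\varphi,R}\Fil^iD .
\end{equation}
\end{prop}
\begin{proof}
Put $\beta_i=\log(x_i/[x_i^\flat])$, so that $\OBdR^+=\BdR^+\llbracket\beta_1,\dots,\beta_d\rrbracket$. For $v\in D_N$ set
\[
e(v)=\exp\big(\textstyle\sum_i\beta_i\partial_i\big)v\in\OBdR^+\otimes_{\iota,R}D_N .
\]
If $g\in G_R$ multiplies $[x_i^\flat]$ by $q^{\psi_i}$, then $g(\beta_i)=\beta_i-\psi_it$ and $g(v)=\exp(\sum\psi_it\partial_i)v$. So $e(v)$ is $G_R$-invariant. The map $e$ is horizontal, and is $R$-linear by Taylor's formula. Its $\OBdR^+$-linear extension is the identity modulo the $\beta_i$, hence bijective. By Theorem \ref{thm:AB}(1), taking invariants gives $e\colon D_N\iso D$. After base change to $O_{L'}$, which sends $\beta_i$ to $0$, the map $e$ becomes Berger's $\varphi$-equivariant identification of $D_{\mathrm{cris}}$ with the $\Gamma_F$-invariants of the Wach module over the open disc \cite[Section II.2]{Ber}. As $D\to D_{L'}$ is injective, $e$ commutes with $\varphi$.

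Setting $\beta_i=0$ in Theorem \ref{thm:AB}(2) gives $\BdR^+\otimes V=\sum_it^{-i}\BdR^+\otimes_{\iota,R}\Fil^iD$ inside $\BdR\otimes_AN$. Now $\varphi$ identifies $\BdR^+$ with the $\pq$-adic completion $B'$ of $\Ainf(\overline R)[1/p]$. Since $\mu$ is a unit of $B'$, we have $B'\otimes V=B'\otimes_AN$. Pulling back by $\varphi$ therefore proves \eqref{eq:hodge} after base change to $B'$. Both sides of \eqref{eq:hodge} are projective over $\widehat A$, and $\widehat A\to B'$ is injective modulo $\pq$, so they are equal.
\end{proof}

Note that the right side of \eqref{eq:hodge} determines the filtration, as one sees by passing to the $\pq$-adic graded pieces.

\section{Strongly divisible lattices}\label{sec:local}

This section classifies Wach modules by their reductions modulo $\mu^m$. From now on $\Fil^{-h}D=D$ and $\Fil^1D=0$, and $m\geqslant2$ satisfies $m>h$.

\subsection{The operator $\cL$}

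For a filtered $(\varphi,\partial)$-module $D$, put
\[
Q_D=(A\otimes_{\varphi,R}D)\Big/\textstyle\sum_{i=0}^h\pq^i\,A\otimes_{\varphi,R}\Fil^{-i}D .
\]
This module is killed by $\pq^h$, so for $j\geqslant h$ there is a projection $\pi\colon\varphi^*D^{(j)}\to Q_D$. By Griffiths transversality, $\sum_i\mu^i\Fil^{-i}D$ generates a $\Gamma$-stable submodule of $D^{(j)}$, and $Q_D$ is the $\pq$-primary part of the Frobenius pullback of the quotient. Hence $\ker\pi$ is $\Gamma$-stable. For an $A$-module $Y$ equipped with a map to $D^{(j)}$, we set
\[
K(Y)=\ker(\varphi^*Y\to Q_D).
\]

\begin{defi}
For an $A$-submodule $\Lambda\subset D^{(j)}$, put $\cL\Lambda=\Phi(K(\Lambda))$. A \emph{lattice} is a finitely generated submodule with $\Lambda[1/p]=D^{(j)}$. A \emph{$q$-lattice} is a $\Gamma$-stable lattice $\Lambda\subset D^{(m)}$ which is flat over $\Zmu/\mu^m$; we write $\overline\Lambda=\Lambda/\mu\subset D$. A $q$-lattice is \emph{strongly divisible} if $\cL\Lambda=\Lambda$.
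\end{defi}

The operator $\cL$ preserves lattices, inclusions and $\Gamma$-stability. It commutes with multiplication by $p$, with reduction $D^{(j+1)}\to D^{(j)}$, and with base change to $O_L$ and $O_{L'}$. For a morphism $f$ of filtered modules, $f(\cL\Lambda)\subset\cL\Lambda'$ whenever $f(\Lambda)\subset\Lambda'$. If $\Lambda$ is a $q$-lattice, then $\overline\Lambda$ is stable under the $\partial_i$, because $(\gamma_i-1)\Lambda\subset\mu\Lambda$ and $\gamma_i\equiv1+\mu\partial_i$ modulo $\mu^2$.

\begin{lem}\label{lem:K}
Let $Y$ be a finitely generated $A$-module with a map to $D^{(m)}$, and let $Q$ be the image of $\varphi^*Y$ in $Q_D$. Let $\omega\in\mu^m\Zmu$, possibly zero, and put $\omega'=\varphi(\omega)/\pq^h$.
\begin{enumerate}
\item[\textup{(1)}] The map $K(Y)/\omega'\to K(Y/\omega)/\omega'$ is bijective.
\item[\textup{(2)}] The sequence $0\to K(Y)/\mu\to(\varphi^*Y)/\mu\to Q/\mu\to0$ is exact.
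\item[\textup{(3)}] If $Y$ is a flat $\Zmu/\omega$-module, then $K(Y)/\omega'$ is flat over $\Zmu/\omega'$.
\end{enumerate}
\end{lem}
\begin{proof}
The kernel of the surjection $K(Y)\to K(Y/\omega)$ is $\omega'\pq^h\varphi^*Y\subset\omega'K(Y)$, which gives (1). The module $Q$ is $p$-torsion free and killed by $\pq^h$, and $\pq\equiv p$ modulo $\mu$. So $Q$ has no $\mu$-torsion, which gives (2).

For (3) we check the conditions of Lemma \ref{lem:flat}. The module $\varphi^*Y$ is flat over $\Zmu/\varphi(\omega)$, so $K(Y)/\mu$ is $p$-torsion free by (2). Suppose that $\mu y=\omega'z$ with $y,z\in K(Y)$. Then $y-(\omega'/\mu)z$ lies in $(\varphi^*Y)[\mu]=(\omega'/\mu)\pq^h\varphi^*Y$. Hence $y\in(\omega'/\mu)K(Y)$.
\end{proof}

In particular, for a $q$-lattice $\Lambda$, the module $K(\Lambda)/\mu^m$ is flat over $\Zmu/\mu^m$. It is therefore $p$-torsion free, and $\Phi$ identifies it with $\cL\Lambda$. Thus $\cL$ preserves $q$-lattices.

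\subsection{A categorical equivalence}

Our aim here is the following.

\begin{thm}\label{thm:local}
The functor $T\mapsto(\OD(T[1/p]),\,N(T)/\mu^m)$ is an equivalence from lattices in log-crystalline representations of $G_R$, with Hodge jumps in $[-h,0]$, to pairs $(D,\Lambda)$ consisting of a filtered $(\varphi,\partial)$-module and a strongly divisible lattice in $D^{(m)}$.
\end{thm}

The quasi-inverse is provided by the next proposition, which holds over $R$ and over $O_L$.

\begin{prop}\label{prop:lift}
Let $\Lambda\subset D^{(m)}$ be strongly divisible. There is a Wach module $N$ with a $(\varphi,\Gamma)$-equivariant identification $N/\mu^m=\Lambda$ such that $\varphi_N^{-1}(N)=K(N)$. It satisfies $D_N=D$, and morphisms of pairs $(D,\Lambda)$ lift uniquely to any such modules.
\end{prop}
\begin{proof}
Through $\Phi\colon K(\Lambda)\to\Lambda$, we regard $K$ as an endofunctor of the category of $A$-modules with a map to $\Lambda$. Put $\omega_n=\mu^h\varphi^n(\mu)^{m-h}$. Then $\omega_0=\mu^m$ and $\omega_{n+1}=\varphi(\omega_n)/\pq^h$. Each $\omega_n$ divides the next, and $\omega_n\to0$ in the $(p,\mu)$-adic topology because $m>h$. Define
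\[
N_0=\Lambda,\qquad N_{n+1}=K(N_n)/\omega_{n+1}.
\]
Strong divisibility says that $N_1/\omega_0=N_0$. If $N_n/\omega_{n-1}=N_{n-1}$, then Lemma \ref{lem:K}(1) gives
\[
N_{n+1}/\omega_n=K(N_n)/\omega_n=K(N_{n-1})/\omega_n=N_n .
\]
Hence $N=\lim_nN_n$ is finitely generated and $N/\omega_n=N_n$. By Lemma \ref{lem:K}(3), each $N_n$ is flat over $\Zmu/\omega_n$, so $N$ is flat over $\Zmu$ by the local criterion. The identifications $K(N)/\omega_{n+1}=N_{n+1}$ give $K(N)\iso N$, and inverting $\pq$ defines $\varphi_N$. The group $\Gamma$ acts on the whole construction, and acts trivially on $N/\mu=\overline\Lambda$. So $N$ is a Wach module.

Taking $\Gamma_F$-invariants in $N[1/p]/\mu^m=D^{(m)}$ gives $D_N=D$. The connections agree since $m\geqslant2$. Finally, if $N$ is any Wach module as in the statement, then Lemma \ref{lem:K}(1) identifies $N/\omega_n$ with $N_n$ functorially, by induction on $n$. This proves the assertion about morphisms.
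\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $N=N(T)$. The submodules $\varphi_N^{-1}(N)$ and $K(N)$ of $(\varphi^*N)[1/\pq]$ agree after inverting $\pq$. By \eqref{eq:hodge} they also agree after inverting $p$. Both are flat over $\Zmu$, so each is the intersection of these two localisations, and they are equal. Hence $N/\mu^m$ is strongly divisible. The functor is fully faithful by Theorem \ref{thm:AB} and Proposition \ref{prop:lift}.

Given $(D,\Lambda)$, write the Wach module of Proposition \ref{prop:lift} as $N(T)$. Then $\OD(T[1/p])=D_N=D$ as $(\varphi,\partial)$-modules. Since $\varphi_N^{-1}(N)=K(N)$, both filtrations satisfy \eqref{eq:hodge}, so they coincide.
\end{proof}

\subsection{Extension from the generic point}

We write $\Lambda_L=O_L\otimes_R\Lambda$, and similarly for other modules.

\begin{prop}\label{prop:extension}
Let $\Lambda\subset D^{(m)}$ be a $q$-lattice such that $\Lambda_L$ is strongly divisible, and put $M=D\cap\overline\Lambda_L$. Suppose that there is an effective divisor $\Delta$ on $\mathrm{Spec}(R/p)$ such that
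\[
\len_x\big(M/\overline{\cL^n\Lambda}\big)\leqslant\ord_x\Delta
\]
for all $n$ and all prime divisors $x$. Then there is a strongly divisible lattice $\Lambda'\subset D^{(m)}$ with $\Lambda'_L=\Lambda_L$.
\end{prop}
\begin{proof}
Let $N_L\subset D_L\pst$ be the Wach module attached to $\Lambda_L$ by Proposition \ref{prop:lift}. It is free over $A_L$, each $N_L/\mu^j$ with $j\geqslant m$ is fixed by $\cL$, and $p^h\Phi(\varphi^*M_L)\subset M_L$. Put
\[
\cF_j=D^{(j)}\cap N_L/\mu^j,\qquad N=\textstyle\lim_j\cF_j=D\pst\cap N_L .
\]
The $\cF_j$ are finite reflexive $R$-modules, and $\cF_1=M$.

We first show that the image of $\cF_j$ in $D^{(m)}$ contains $\cL^n\Lambda$ for some $n$ depending on $j$. This is clear for $j=m$. Let $j\geqslant m$, and let $Y\subset N_L/\mu^{j+1}$ be the preimage of $\cF_j$. For some $c\geqslant 0$ it is contained in
\[
Y_c=D^{(j+1)}+p^{-c}\mu^jM_L .
\]
Since $A\otimes_{\varphi,A}A_L=A_L$, we may apply $\cL$ to $A$-submodules of $D_L^{(j+1)}$. As $\varphi(\mu^j)\equiv p^j\mu^j$ modulo $\mu^{j+1}$ and $j>h$, we get $\cL Y_c\subset Y_{c-1}$. Therefore
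\[
\cL^cY\subset Y_0\cap N_L/\mu^{j+1}=\cF_{j+1}+\mu^jM_L .
\]
Reducing modulo $\mu^j$, we find that the image of $\cF_{j+1}$ contains $\cL^c\cF_j$. The claim follows by induction.

By the hypothesis on $\Delta$, Lemma \ref{lem:ML} now applies to the $\cF_j$. So the image of $N$ in $M$ contains some $\overline{\cL^n\Lambda}$, and hence spans both $D$ and $M_L$. The kernel of $N\to M$ is $\mu N$. It follows that $N$ is finitely generated over $A$ and flat over $\Zmu$, and that its base changes to $A_L$ and $R[1/p]\pst$ are $N_L$ and $D\pst$. It is also $\Gamma$-stable.

It remains to treat the Frobenius. We have $A=A_L\cap R[1/p]\pst$, and a reflexive $A$-module is the kernel of a map of finite free modules. Hence it is the intersection of its base changes to these two flat $A$-algebras. Applied to the double dual of $N$, this shows that $N$ is reflexive. Applied to $\varphi^*N$, it shows that $\Phi$ identifies $\varphi^*N$ with $D\pst\cap\Phi(\varphi^*N_L)$. Since $Q_D\subset Q_{D_L}$, we obtain $\Phi(K(N))=D\pst\cap\Phi(K(N_L))=N$. Thus $\Lambda'=N/\mu^m$ is as required.
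\end{proof}

\section{Hodge and Newton degrees}\label{sec:degrees}

In this section we globalise $q$-lattices and attach a degree to them. Let $\kappa$ be finite, $X$ a connected smooth projective $O_F$-scheme of relative dimension $d\geqslant1$, and $Z$ a relative simple normal crossing divisor. Fix an ample class $H$. The degree of a coherent sheaf on either fibre of $X$ is $c_1\cdot H^{d-1}$. Fix also a finite covering of the $p$-adic completion of $(X,Z)$ by small charts $\mathrm{Spf}\,R_\alpha$. They share the field $k$ and the ring $O_L$, but their Frobenius lifts differ.

\subsection{Filtered log $F$-isocrystals}

A \emph{filtered log $F$-isocrystal} is a filtered vector bundle $D$ on $X_F$ with an integrable logarithmic connection, together with Frobenius structures which make each restriction $D_\alpha$ a filtered $(\varphi,\partial)$-module and which correspond on overlaps under the Taylor isomorphisms. The Frobenius structure forces the connection to be convergent with nilpotent residues (cf.\ \cite[Remark 7.1.4]{Ked}). By the residue formula, every saturated horizontal subsheaf of $D$ has degree zero.

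A \emph{subobject} is a saturated subsheaf $D'$ stable under the connection and Frobenius, with the induced filtration. We let $t_H(D')$ and $t_N(D')$ be the invariants of $D'_{L'}$, formed in any chart, and we define weak admissibility and $d_H(D)$ as in the introduction.

We call $D$ \emph{admissible} if there is a Kummer \'etale $\Zp$-local system on $(X_F,Z_F)$ whose restrictions $T_\alpha$ are log-crystalline, with isomorphisms $\OD(T_\alpha[1/p])\simeq D_\alpha$ which agree on overlaps. If every $D_\alpha$ is admissible, the corresponding representations $V_\alpha$ are canonically identified on the overlaps, and these are connected. So $D$ is admissible exactly when, in addition, there are stable lattices $T_\alpha\subset V_\alpha$ which coincide over $L$. In particular, direct summands of admissible objects are admissible.

\subsection{Global $q$-lattices}

Let $\mathbb C$ be a completed algebraic closure of $L$, and write $\Ainf=\Ainf(O_{\mathbb C})$ and $\xi=\mu/\varphi^{-1}(\mu)$. Choosing roots of the coordinates gives Frobenius-equivariant maps $\iota_\alpha\colon A_\alpha=R_\alpha\llbracket\mu\rrbracket\to A_L\to\Ainf$. They are flat, as in \cite[Lemma 4.30]{BMS}, and on $O_L$ they agree modulo $\xi$. A power of $\xi$ is divisible by $p$ in $\Ainf/\mu^m$. So the Taylor series of the convergent connection defines a transitive system of Frobenius-equivariant isomorphisms
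\[
\epsilon_{\alpha\beta}\colon\Ainf\otimes_{A_\alpha}D_\alpha^{(m)}\iso\Ainf\otimes_{A_\beta}D_\beta^{(m)} .
\]
Modulo $\xi$, they are the identity of $\mathbb C\otimes_LD_L$.

\begin{defi}\label{defi:global}
A \emph{$q$-lattice on $X$} is a family $\Lambda=(\Lambda_\alpha)$ of $q$-lattices $\Lambda_\alpha\subset D_\alpha^{(m)}$ such that $\epsilon_{\alpha\beta}(\Ainf\otimes\Lambda_\alpha)=\Ainf\otimes\Lambda_\beta$ for all $\alpha,\beta$.
\end{defi}

By Griffiths transversality, $\epsilon_{\alpha\beta}$ preserves the submodules generated by $\sum_i\xi^i\Fil^{-i}D$. Since $\varphi(\xi)=\pq$, the pullback $\varphi^*\epsilon_{\alpha\beta}$ preserves the kernels of $\pi$. By flatness of the $\iota_\alpha$, it follows that $\cL\Lambda=(\cL\Lambda_\alpha)$ is again a $q$-lattice on $X$.

\begin{prop}\label{prop:glue}
The isocrystal $D$ is admissible if and only if $\cL$ fixes a $q$-lattice on $X$.
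\end{prop}
\begin{proof}
By Theorem \ref{thm:local}, we may assume that each $D_\alpha$ is admissible. Choose stable lattices $T_\alpha$, and let $V$ be the common restriction of the $V_\alpha$ to $L$. We must show that $T_\alpha=T_\beta$ in $V$ if and only if $\epsilon_{\alpha\beta}$ identifies the reductions modulo $\mu^m$ of the modules $\widetilde N_\alpha=\Ainf\otimes N(T_\alpha)$ and $\widetilde N_\beta$.

These are finite free Breuil--Kisin--Fargues modules. Recall that $\widetilde N\mapsto(T,\BdR^+\otimes\widetilde N)$ is an equivalence from such modules to pairs consisting of a finite free $\Zp$-module $T$ and a $\BdR^+$-lattice in $\BdR\otimes T$ \cite[Theorem 4.28]{BMS}. By the proof of Proposition \ref{prop:comparison}, the lattice attached to $\widetilde N_\alpha$ is $\BdR^+\otimes_{\iota_\alpha}D_L$, embedded in $\BdR\otimes V$ by specialising the de Rham comparison at $\iota_\alpha$. That comparison is horizontal, so the lattices for $\alpha$ and $\beta$ coincide through the Taylor isomorphism. Hence the identity of $V$ induces a Frobenius-equivariant isomorphism $u\colon\widetilde N_\alpha[1/p]\iso\widetilde N_\beta[1/p]$, congruent to $\epsilon_{\alpha\beta}$ modulo $\xi^m$. Moreover, $T_\alpha=T_\beta$ if and only if $u(\widetilde N_\alpha)=\widetilde N_\beta$.

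By Frobenius equivariance and induction, $u\equiv\epsilon_{\alpha\beta}$ modulo $\varphi^{-n}(\xi)^m$ for all $n\geqslant0$. The $\varphi^{-n}(\xi)$ generate distinct primes with intersection $(\mu)$ \cite[Lemma 3.23]{BMS}, so $u\equiv\epsilon_{\alpha\beta}$ modulo $\mu^m$. This proves one implication.

Conversely, suppose that $u(\widetilde N_\alpha)\subset\widetilde N_\beta+\omega_n\widetilde N_\beta[1/p]$, with $\omega_n$ as in Proposition \ref{prop:lift}; for $n=0$ this is our assumption. Use the Frobenius to view $\pq^h\varphi^*\widetilde N\subset\widetilde N\subset\varphi^*\widetilde N$, the last quotient being $p$-torsion free. Pulling back by $\varphi$ gives $u(\widetilde N_\alpha)\subset\varphi^*\widetilde N_\beta+\omega_{n+1}\widetilde N_\beta[1/p]$. Intersecting with $\widetilde N_\beta[1/p]$ gives the inclusion for $n+1$. As the rings $\Ainf/\omega_n$ are $p$-torsion free and $\omega_n\to0$, the matrix of $u$ is integral. By symmetry $u(\widetilde N_\alpha)=\widetilde N_\beta$.
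\end{proof}

\subsection{The Newton degree}

A \emph{reflexive lattice} is a reflexive coherent sheaf $M$ on $X$ with $M[1/p]=D$. Such lattices correspond to $O_L$-lattices in $D_L$, through $M=D\cap M_L$. By d\'evissage, the degree extends additively to coherent sheaves killed by a power of $p$. For $M'\subset M$ we put $[M:M']=\deg(M/M')$, and we extend this symbol additively to all pairs. Note that $[M:pM]=\deg D=0$.

Call $M$ \emph{compatible} if the $\epsilon_{\alpha\beta}$ identify the modules $\Ainf/\mu\otimes_{\iota_\alpha}M$. In that case they also identify the base changes of the lattices $\Phi(\varphi^*M)$ formed in the various charts. Reducing modulo $\xi$, we see that these lattices have the same base change to $O_L$. They therefore glue to a compatible reflexive lattice, denoted $\varphi^*M$. In the same way, for a $q$-lattice $\Lambda$ on $X$, the reflexive hulls of the $\overline\Lambda_\alpha$ glue to a compatible horizontal lattice $M(\Lambda)$. We measure the failure of reflexivity by the effective divisor
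\[
\Delta(\Lambda)=\textstyle\sum_x\max_\alpha\len_x\big(M(\Lambda)/\overline\Lambda_\alpha\big)\cdot x ,
\]
where $x$ runs through the prime divisors of $X_\kappa$ and $\alpha$ through the charts meeting $x$.

\begin{defi}\label{defi:newton}
For a $q$-lattice $\Lambda$ on $X$ with $M=M(\Lambda)$, put
\[
d_N(\Lambda)=\tfrac1p\big([M:\varphi^*M]+(p-1)\deg\Delta(\Lambda)\big).
\]
Let $d_N(D)=\inf_\Lambda d_N(\Lambda)$, with $\inf\emptyset=+\infty$.
\end{defi}

The second term accounts for the passage to the reflexive hull: Frobenius pullback multiplies colengths along divisors by $p$. Neither $d_N$ nor $d_H$ changes under Tate twists.

\begin{prop}\label{prop:scaling}
For $q$-lattices $\Lambda$ and $\Lambda'$ on $X$, we have
\begin{align}
d_N(\Lambda')-d_N(\Lambda)&=\tfrac{p-1}{p}\big(\deg\Delta(\Lambda')-\deg\Delta(\Lambda)-[M(\Lambda'):M(\Lambda)]\big),\label{eq:difference}\\
d_N(\cL\Lambda)-d_H(D)&=p\,\big(d_N(\Lambda)-d_H(D)\big).\label{eq:scaling}
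\end{align}
\end{prop}

The $\Lambda_\alpha$ do not glue to a sheaf on $X$, so the proof needs a more flexible notion of degree. Let $\mathcal C$ be the category of families $Y=(Y_\alpha)$ of finitely generated $A_\alpha$-modules, equipped with a transitive system of isomorphisms between the $\Ainf\otimes Y_\alpha$. It is abelian, as the $\iota_\alpha$ are flat, and $\varphi^*$ acts on it. Choose for each prime divisor $x$ a chart $s(x)$ meeting $x$.

The residue field of $\Ainf$ is an algebraic closure $\overline k$ of $k$, and all $\iota_\alpha$ induce the same embedding of $k$. For $f\ne0$ in a finite extension $k'/k$, put $\ord_xf=\ord_x(N_{k'/k}f)/[k':k]$. Then $\sum_x\ord_x(f)\deg x=0$. If $Y\in\mathcal C$ is killed by $(p,\mu)$, the $Y_\alpha$ are coherent sheaves on open subsets of $X_\kappa$, and the lines $\overline k\otimes\det Y_\alpha$ are identified. Choose a generator of this line. For each $x$, write it as $f_x\in\overline k{}^\times$ times a local generator of $\det Y_{s(x)}$ at $x$, and put
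\[
\deg_sY=\textstyle\sum_x\ord_x(f_x)\deg x .
\]
This finite sum is independent of the generator and additive in exact sequences. By d\'evissage it extends to the objects killed by a power of $(p,\mu)$. It has two evident properties.
\begin{enumerate}
\item[(a)] If the $Y_\alpha$ are the restrictions of a coherent sheaf on $X_\kappa$, and the isomorphisms are the identity over $\overline k$, then $\deg_sY$ is the degree of that sheaf.
\item[(b)] If the $Y_\alpha$ vanish generically, then $\deg_sY=\sum_x\len_x(Y_{s(x)})\deg x$.
\end{enumerate}

\begin{proof}[Proof of Proposition \ref{prop:scaling}]
Compatible lattices define objects of $\mathcal C$ killed by $\mu$. Let $M'\subset M$ be compatible. Filtering by the $M'+p^jM$ and using (a), we get $\deg_s(M/M')=[M:M']$. The object $\varphi^*M/\varphi^*M'$ is isomorphic to $\varphi^*(M/M')/\mu$, whose graded pieces are the Frobenius pullbacks on $X_\kappa$ of those of $M/M'$. Hence $[\varphi^*M:\varphi^*M']=p[M:M']$. This extends to all compatible pairs and gives \eqref{eq:difference}.

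Next, let $Q=(\pi(\varphi^*\Lambda_\alpha))\in\mathcal C$. We claim that
\begin{equation}\label{eq:degQ}
\deg_s(Q/\mu)=-p\,d_H(D).
\end{equation}
The $\pq$-adic filtration of $Q_{D_\alpha}$ has graded pieces $A_\alpha/\pq\otimes_{\varphi,R_\alpha}D/\Fil^{-i}D$, for $0\leqslant i<h$. Over $\Ainf$ they are glued by the Frobenius pullback of the identity of $\mathbb C\otimes D/\Fil^{-i}D$. Let $Q_i$ be the graded pieces of the induced filtration of $Q$. They have no $\mu$-torsion, so $\deg_s(Q/\mu)=\sum_i\deg_s(Q_i/\mu)$.

Choose a coherent lattice $\cG_i$ in $D/\Fil^{-i}D$ on $X$, and let $G_i\in\mathcal C$ have components $A_\alpha/\pq\otimes_{\varphi,R_\alpha}\cG_i$. After scaling, $G_i\subset Q_i$, with quotient $C$ killed by a power of $(p,\mu)$. The exact sequence
\[
0\to C[\mu]\to G_i/\mu\to Q_i/\mu\to C/\mu\to0
\]
and the equality $\deg_sC[\mu]=\deg_s(C/\mu)$ give $\deg_s(Q_i/\mu)=\deg_s(G_i/\mu)$. Now $G_i/\mu$ is the Frobenius pullback of $\cG_i/p$, so by (a) its degree is $p\deg(D/\Fil^{-i}D)$. Summing over $i$ proves \eqref{eq:degQ}.

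Finally, take $\Lambda'=\cL\Lambda$, $M=M(\Lambda)$ and $M'=M(\Lambda')$. Put $c=\deg_s(M/\overline\Lambda)$ and $c'=\deg_s(M'/\overline{\Lambda'})$. Let $d_s$ and $d'_s$ be defined like $d_N(\Lambda)$ and $d_N(\Lambda')$, with $c$ and $c'$ in place of $\deg\Delta$. Lemma \ref{lem:K}(2) and \eqref{eq:degQ} give
\[
-p\,d_H(D)=[\varphi^*M:M']-pc+c',
\]
that is, $c'-c-[M':M]=p(d_s-d_H(D))$. As in \eqref{eq:difference}, the left side equals $\frac{p}{p-1}(d'_s-d_s)$. Therefore $d'_s-d_H(D)=p(d_s-d_H(D))$. By (b), taking the maximum over all choices of $s$ gives \eqref{eq:scaling}.
\end{proof}

\section{The admissibility theorem}\label{sec:main}

We keep the setting of Section \ref{sec:degrees}. This section is devoted to the following result, which holds for every choice of $m$ and of the atlas.

\begin{thm}\label{thm:main}
Let $D$ be a filtered log $F$-isocrystal on $(X,Z)$. Then $d_H(D)\leqslant d_N(D)$. Moreover, $D$ is admissible if and only if it is weakly admissible and $d_H(D)=d_N(D)$.
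\end{thm}

If there is no $q$-lattice on $X$, then $d_N(D)=+\infty$ and $D$ is not admissible, by Proposition \ref{prop:glue}. So we assume that one exists.

\subsection{Horizontal lattices}

\begin{lem}\label{lem:langton}
There is a horizontal reflexive lattice $M^0$ such that, with $e(M)=[M:M^0]$, the following hold for horizontal reflexive lattices $M$.
\begin{enumerate}
\item[\textup{(1)}] We have $e(M)\leqslant0$. Replacing $M$ by $M\cap p^jM^0$, or by the reflexive hull of $M+p^jM^0$, does not decrease $e$.
\item[\textup{(2)}] For given $b$ and $C$, only finitely many $M$ satisfy $p^bM^0\subset M\subset p^{-b}M^0$ and $e(M)\geqslant-C$.
\end{enumerate}
\end{lem}
\begin{proof}
The connection $D$ is slope semistable of degree zero and has a horizontal lattice. By Langton's theorem in the form \cite[Theorem 5.1]{Lan}, applied to the logarithmic tangent algebroid, it has a horizontal lattice $M^0$ whose reduction is slope semistable as a connection. We may take $M^0$ reflexive.

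To prove $e(M)\leqslant 0$, scale so that $M\supset M^0$. Then $M/M^0$ is a successive extension of horizontal subsheaves of $M^0/p$, and these have degree at most $0$. The rest of (1) follows, because the values of $e$ on the intersection and on the hull of the sum are non-positive and add up to at least $e(M)$.

For (2), put $M_j=M\cap p^jM^0$, so that $M_b=p^bM^0$ and $M_{-b}=M$. By (1), $M_{j-1}/M_j$ is a saturated subsheaf of $p^{-1}M_j/M_j$ of degree at least $-C$. Such subsheaves form a bounded family \cite[Lemma 1.7.9]{HL}, hence a finite set, since $\kappa$ is finite. We conclude by descending induction on $j$.
\end{proof}

\begin{lem}\label{lem:finite}
Consider a set of $q$-lattices $\Lambda$ on $X$ on which $d_N$ is bounded above. Then $e(M(\Lambda))$ is bounded below, and all $\Delta(\Lambda)$ are bounded by one divisor $\Delta$. If, in one chart, the $\Lambda_L$ lie between two fixed lattices, then only finitely many $\Lambda_L$ occur.
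\end{lem}
\begin{proof}
By \eqref{eq:difference}, the sum of the non-negative numbers $\deg\Delta(\Lambda)$ and $-e(M(\Lambda))$ is bounded. There are only finitely many effective divisors of bounded degree on $X_\kappa$. This proves the first assertion.

For the second, note that $\Lambda_L$ in one chart determines it in all others. We show by induction on $j\leqslant m$ that $\Lambda_L/\mu^j$ takes finitely many values. For $j=1$ this is Lemma \ref{lem:langton}(2). Suppose that $\Lambda_L$ and $\Lambda'_L$ agree modulo $\mu^j$, with $1\leqslant j<m$, and put $M=M(\Lambda)$. For $v\in M_L$, choose a lift $\lambda\in\Lambda_L$ and an element $\lambda'\in\Lambda'_L$ congruent to $\lambda$ modulo $\mu^j$. Then $v\mapsto(\lambda-\lambda')/\mu^j$ defines a homomorphism
\[
\delta\colon M_L\to D_L/M_L ,
\]
which, together with $\Lambda$, determines $\Lambda'_L/\mu^{j+1}$. It is killed by a fixed power of $p$. It does not depend on the chart, because its base changes to $\Ainf/\mu$ correspond under the $\epsilon_{\alpha\beta}$, which are the identity modulo $\xi$.

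We now bound the poles of $\delta$. Localise at a prime divisor $x$, let $f$ lift a uniformiser at $x$, and put $\ell=\ord_x\Delta$. For $v\in M$, the element $f^\ell v$ lifts to some $\lambda\in\Lambda$. The colength of $\Lambda'/\mu^j$ in $D^{(j)}\cap\Lambda'_L/\mu^j$ is at most $j\ell$, so $f^{j\ell}\lambda$ is congruent modulo $\mu^j$ to an element of $\Lambda'$. Hence $f^{m\ell}\delta$ maps $M$ into $D/M$ at $x$. The homomorphisms with this property at every $x$ form a group. Its $p$-torsion embeds into the global sections of a coherent sheaf on $X_\kappa$, and so is finite. Thus there are finitely many possible $\delta$.
\end{proof}

\subsection{Orbits at the generic point}

Fix a chart. The filtered $\varphi$-module $D_{L'}$ has a Harder--Narasimhan filtration for the slope $(t_H-t_N)/\dim$. Let $D^+\subset D_{L'}$ be the step which collects the positive slopes. For a $q$-lattice $\Lambda$ on $X$, put $\Lambda_n=\cL^n\Lambda$ and $M_n=M(\Lambda_n)$.

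\begin{lem}\label{lem:slopes}
Every $O_{L'}$-lattice of $D^+$ is contained in $M_{n,L'}$ for all large $n$. The images of the $M_{n,L'}$ in $D_{L'}/D^+$ are contained in a fixed lattice. If $D_{L'}$ is weakly admissible, then the $\Lambda_{n,L}$ lie between two fixed lattices.
\end{lem}
\begin{proof}
We work over $O_{L'}$. By Theorems \ref{thm:CF} and \ref{thm:local}, a weakly admissible module has a lattice fixed by $\cL$. As $\cL$ is monotone and commutes with scaling, each orbit then lies between two lattices. This proves the last assertion.

Call a filtered $\varphi$-module $E$ \emph{expanding} if $p^{-1}\Sigma\subset\cL^n\Sigma$ for some lattice $\Sigma\subset E^{(m)}$ and some $n\geqslant1$. Call it \emph{non-expanding} if $\cL^n\Sigma\subset\Sigma$ for some such $\Sigma$ and $n$. By monotonicity and functoriality, it suffices to show that $D^+$ is expanding and that $D_{L'}/D^+$ is non-expanding.

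Let $E$ be semistable of slope $\lambda$, and let $S$ be an isoclinic isocrystal of Newton slope $\lambda$, with trivial filtration and a lattice $S^0$. Then $E\otimes S$ is weakly admissible by the tensor product theorem \cite{Tot}. So the lattices $\cL^n(\Sigma\otimes S^0)=\cL^n\Sigma\otimes\varphi^n(S^0)$ lie between two lattices, and hence so do the $p^{\lfloor n\lambda\rfloor}\cL^n\Sigma$. Thus $E$ is expanding if $\lambda>0$ and non-expanding if $\lambda<0$. If $\lambda=0$ it has a fixed lattice.

It remains to see that both properties pass to strict extensions $0\to E_1\to E\to E_2\to0$. Split such a sequence as filtered vector spaces. Then $\pi$ is diagonal and $\Phi$ is triangular. So for given $\Sigma_1$, $\Sigma_2$ and $n$, and for $c$ large,
\[
\cL^n(p^{-c}\Sigma_1\oplus\Sigma_2)=p^{-c}\cL^n\Sigma_1\oplus\cL^n\Sigma_2 .
\]
Taking for $n$ a common multiple of the exponents for $E_1$ and $E_2$ completes the proof.
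\end{proof}

\begin{lem}\label{lem:algebraic}
If $e(M_n)\geqslant-C$ for all $n$, then $D^+=D'_{L'}$ for a subobject $D'\subset D$.
\end{lem}
\begin{proof}
Fix $j\geqslant0$, and let $F_j$ be the reflexive hull of $(p^bM_n\cap M^0)+p^jM^0$, where first $b$ and then $n$ are chosen large. By Lemma \ref{lem:slopes},
\[
F_{j,L'}=(D^+\cap M^0_{L'})+p^jM^0_{L'} .
\]
So $F_j$ does not depend on $b$ and $n$. It is horizontal, and $-C\leqslant e(F_j)\leqslant0$ by Lemma \ref{lem:langton}(1). The intersection $E=\bigcap_jF_{j,L}$ is a horizontal direct summand of $M^0_L$, with $F_{j,L}=E+p^jM^0_L$ and $E_{L'}[1/p]=D^+$. Thus $E[1/p]$ is stable under the Frobenius of our chart. By the Taylor formula it is stable under the Frobenius of every chart.

The sheaves $\cQ_j=F_j/F_{j+1}$ are torsion free on $X_\kappa$, and multiplication by $p$ gives generically bijective maps $\cQ_0\subset\cQ_1\subset\cdots$. Their degrees are non-decreasing integers, with partial sums $-e(F_j)\in[0,C]$. Hence all these degrees vanish, and every $\cQ_j$ lies in the reflexive hull of $\cQ_0$. The chain therefore stabilises at some $j_0$, which means that
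\[
F_j=p^{j-j_0}F_{j_0}+F_{j+1}\qquad(j\geqslant j_0).
\]
On any chart $R_\beta$, successive approximation shows that each section of $F_{j_0+1}$ is congruent modulo $pM^0$ to an element of $E\cap D_\beta$. Since $F_{j_0+1}$ generically spans $E/p$, the module $E\cap D_\beta$ spans $E$. So the saturated submodules $E[1/p]\cap D_\beta$ all have base change $E[1/p]$ to $L$. They glue, and by GAGA they define the required subobject.
\end{proof}

\subsection{Proof of the theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:difference} and Lemma \ref{lem:langton}(1), $d_N$ is bounded below. By \eqref{eq:scaling},
\[
d_N(\cL^n\Lambda)-d_H(D)=p^n\big(d_N(\Lambda)-d_H(D)\big).
\]
Hence $d_N(\Lambda)\geqslant d_H(D)$ for every $\Lambda$.

Suppose that $D$ is admissible. Then $D_{L'}$ is admissible, so $D$ is weakly admissible. Proposition \ref{prop:glue} gives a fixed $q$-lattice $\Lambda$, and \eqref{eq:scaling} forces $d_N(\Lambda)=d_H(D)$.

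Conversely, suppose that $D$ is weakly admissible and that $d_N(D)=d_H(D)$. Since $d_N$ takes values in $p^{-1}\mathbb Z$, its infimum is attained at some $\Lambda$. Then $d_N(\Lambda_n)=d_H(D)$ for all $n$. By Lemma \ref{lem:finite}, $e(M_n)$ is bounded below and $\Delta(\Lambda_n)\leqslant\Delta$. By Lemma \ref{lem:algebraic}, $D^+$ comes from a subobject, so weak admissibility gives $D^+=0$. As $t_H(D)=t_N(D)$, the module $D_{L'}$ is weakly admissible. Lemmas \ref{lem:slopes} and \ref{lem:finite} now show that the $\Lambda_{n,L}$ form a finite set. After replacing $\Lambda$ by an iterate, we have $\Lambda_{r,L}=\Lambda_{0,L}$ in every chart, for some $r\geqslant1$.

Let $\widetilde D=D^{\oplus r}$, with Frobenius $(v_0,\dots,v_{r-1})\mapsto(\varphi v_{r-1},\varphi v_0,\dots,\varphi v_{r-2})$. Then $\widetilde\Lambda=\Lambda_0\oplus\dots\oplus\Lambda_{r-1}$ is a $q$-lattice on $X$, its base change to $O_L$ is strongly divisible, and $\Delta(\cL^n\widetilde\Lambda)\leqslant r\Delta$ for all $n$. Proposition \ref{prop:extension} gives strongly divisible lattices on all charts, with the same base change to $O_L$ as $\widetilde\Lambda$. The condition of Definition \ref{defi:global} only involves this base change, so they form a fixed $q$-lattice on $X$. By Proposition \ref{prop:glue}, $\widetilde D$ is admissible. The diagonal copy of $D$ is a direct summand of $\widetilde D$, so $D$ is admissible.
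\end{proof}

\subsection{Some examples}

We first compute the Newton degree in small weights, and then show that the equality $d_H=d_N$ is a real restriction.

\begin{exam}\label{exam:small}
Suppose that $m\leqslant p-1$. Then $\gamma_i=\sum_{n<m}\binom{\partial_i}{n}\mu^n$ has no denominators. The ring $\Ainf/\mu^m$ is $p$-torsion free with a Frobenius lift, and $\varphi(\xi)=\pq$ is divisible by $p$ in it. So $\xi$ has divided powers there, and the Taylor series is integral on any horizontal lattice. Hence $M^0[\mu]/\mu^m$ is a $q$-lattice on $X$. By \eqref{eq:difference},
\[
d_N(D)=\tfrac1p[M^0:\varphi^*M^0],
\]
where $M^0$ is any horizontal reflexive lattice with semistable reduction.
\end{exam}

\begin{exam}\label{exam:counter}
Let $p\geqslant3$, and let $X_\kappa$ be a component of the good reduction of a compact Shimura curve over $\mathbb Q$, with neat level and genus $g\geqslant3$. Enlarge $\kappa$ so that it has a rational supersingular point $x$. Let $M$ be the Dieudonn\'e crystal of the associated $p$-divisible group of height two, and $\omega\subset\overline M=M/p$ its Hodge bundle. The Kodaira--Spencer map is an isomorphism, so $\deg\omega=g-1$, and $\overline M$ is stable as a connection. The cokernel of Frobenius is the Frobenius pullback of $\omega$. By Example \ref{exam:small} with $m=2$, the isocrystal $D=M[1/p]$ has $d_N(D)=g-1$ on every lift of $X_\kappa$.

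We lift the curve together with the line bundle $\overline P=\omega(-x)$ and the inclusion $\overline\sigma\colon\overline P\to\overline M$. The connection gives a map from the Atiyah algebra of $\overline P$ to $\mathcal Hom(\overline P,\overline M)$, by differentiating $\overline\sigma$. This map is injective, with cokernel $\mathcal E=\mathcal Hom(\overline P,\overline M/\omega)|_{2x}$. It is therefore surjective on $H^1$. So the triple lifts from $W_n(\kappa)$ to $W_{n+1}(\kappa)$ for all $n$, and the lifts form a torsor under $H^0(\mathcal E)$. We obtain a triple $(X,P,\sigma)$ over $O_F$.

Near $x$ we have $\sigma=(\sigma_1,\sigma_2)$, where $\sigma_1$ is a local coordinate and $p$ divides $\sigma_2$. Using the action of $H^0(\mathcal E)$, we may arrange that $\sigma_2$ is non-zero modulo $p^2$ at the zero of $\sigma_1$. Then $\Fil^1D=\sigma(P)[1/p]$ is a subbundle of $D$, and we give $D$ the resulting filtration with jumps $0$ and $1$.

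Every classical fibre of $D$ is weakly admissible. Indeed, over an ordinary point $\Fil^1$ reduces to $\omega$ and so differs from the unit root line, and over a supersingular point there is no sub-isocrystal of rank one. The line bundle $\Fil^1D$ has degree $g-2>0$, so it is not horizontal, and the graded Higgs bundle is stable. Nevertheless $d_H(D)=g-2<d_N(D)$, so $D$ does not come from a crystalline $\Zp$-local system.
\end{exam}

\appendix
\section{Two lemmas of commutative algebra}

\begin{lem}\label{lem:flat}
Let $\omega\in\mu\Zmu$, possibly zero, and let $Y$ be a finitely generated $A/\omega$-module. Then $Y$ is flat over $\Zmu/\omega$ if and only if $Y/\mu$ is $p$-torsion free and $Y[\mu]=(\omega/\mu)Y$.
\end{lem}
\begin{proof}
We have $\mathrm{Tor}_1^{\Zmu/\omega}(Y,\Zp)=Y[\mu]/(\omega/\mu)Y$, and $\mu$ lies in the Jacobson radical of $A$. So this is the local criterion of flatness \cite[Theorem 22.3]{Mat}.
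\end{proof}

\begin{lem}\label{lem:ML}
Let $\cF_j\subset D^{(j)}$, for $j\geqslant1$, be $A$-submodules which are finite and reflexive over $R$. Assume that reduction and multiplication by $\mu^j$ give exact sequences $0\to\cF_i\to\cF_{i+j}\to\cF_j$. Let $I_j$ be the image of $\cF_j$ in $\cF_1$. Assume that, for the primes $\mathfrak p$ of height at most two, $\len_{\mathfrak p}(\cF_1/I_j)\leqslant c_{\mathfrak p}$ for all $j$, where almost all $c_{\mathfrak p}$ vanish. Then the image of $\lim_j\cF_j$ in $\cF_1$ contains some $I_j$.
\end{lem}
\begin{proof}
Let $\cT$ be the set of primes of $R$ of height at least three, and write $H^i_\cT$ for local cohomology with support in $\cT$. A finite reflexive module $\cF$ sits in an exact sequence $0\to\cF\to P_0\to P_1\to C\to0$ with $P_0$ and $P_1$ finite free. As $R$ is regular, $H^0_\cT(\cF)=H^1_\cT(\cF)=0$, and $H^2_\cT(\cF)=H^0_\cT(C)$ is finitely generated.

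For $i\geqslant j$, the image of $\cF_i$ in $\cF_j$ has colength at most $jc_{\mathfrak p}$ at $\mathfrak p\notin\cT$, as one sees from the $\mu$-adic filtration. So these images stabilise outside $\cT$. Let $\cG_j\subset\cF_j$ consist of the elements lying in the stable image at every $\mathfrak p\notin\cT$. Then $H^0_\cT(\cG_j)=H^1_\cT(\cG_j)=0$. The sequences $0\to\cG_i\to\cG_{i+j}\to\cG_j$ are exact, and the last map has cokernel supported in $\cT$. We obtain natural connecting maps
\[
\delta_{i,j}\colon\cG_j\to H^2_\cT(\cG_i),
\]
with kernel the image of $\cG_{i+j}$. The map $\delta_{1,j}$ factors through every $\delta_{i,j}$. For large $i$, the reduction $\cG_i\to\cG_1$ factors through $\cF_i$. Hence the images of all $\delta_{1,j}$ lie in one finitely generated module. They increase with $j$, because $\delta_{1,j+1}(\mu y)=\delta_{1,j}(y)$. So they are constant for $j\geqslant j_0$.

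For $j>j_0$, any $y\in\cG_j$ can therefore be corrected by an element of $\mu^{j-j_0}\cG_{j_0}$ so that it lifts to $\cG_{j+1}$. Iterating, we see that each element of $\cG_{j_0+1}$ is congruent modulo $\mu$ to an element of $\lim_j\cG_j$. Since $\cG_{j_0+1}$ contains the image of $\cF_j$ for large $j$, the lemma follows.
\end{proof}

\end{document}
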